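\documentclass[11pt, a4paper, oneside]{amsart}

\usepackage{amsmath, amsthm, amssymb, esint}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks, citecolor = blue]{hyperref}

\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tL}{\widetilde{\Lambda}}

\newtheorem{TheoremLetter}{Theorem}
\renewcommand{\theTheoremLetter}{\Alph{TheoremLetter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Multilinear singular integrals in UMD spaces]{Multilinear singular integrals in tensor products of UMD spaces}
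\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the tuples of infinite dimensional UMD spaces to which all $m$-linear Calder\'on--Zygmund operators extend, whichever bounded multilinear map is used to multiply the vectors. For $m\leq 2$ it is known that there is no restriction. We show that for $m\geq 3$ the UMD property is not enough: the extensions are bounded if and only if the reciprocal cotype indices of any four of the spaces, the dual of the target included, add up to more than $1$. Under this condition we obtain sparse and weighted bounds. Without it, one fixed Coifman--Meyer multiplier fails to extend, and we give an explicit trilinear counterexample on $\ell^4$. Our approach is to carry the tensor product extension of Kakaroumpas and Nieraeth over to projective tensor products of Banach spaces, where the problem becomes one of Young integration.
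\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Burkholder--Bourgain--Figiel theorem}
A linear operator $T$ on scalar functions acts on functions with values in a Banach space $X$ through the rule $T(gx):=(Tg)x$, where $g$ is a scalar function and $x\in X$. Burkholder \cite{Bu83} and Bourgain \cite{Bo83} proved that, for $1<p<\infty$, the Hilbert transform is bounded on $L^p(\R;X)$ exactly when $X$ has the UMD property. Figiel \cite{Fi90} then showed that this property suffices for all Calder\'on--Zygmund operators.

Now let $T$ be an $m$-linear Calder\'on--Zygmund operator, as studied by Coifman and Meyer \cite{CM78} and by Grafakos and Torres \cite{GT02}. To apply $T$ to functions with values in Banach spaces $X_1,\ldots,X_m$, one needs a way of multiplying vectors, that is, a bounded $m$-linear map $\Pi:X_1\times\cdots\times X_m\to Y$. One then sets
\[
T_\Pi(g_1x_1,\ldots,g_mx_m):=T(g_1,\ldots,g_m)\,\Pi(x_1,\ldots,x_m).
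\]
The multilinear counterpart of Figiel's theorem would say that
\begin{equation}\label{eq:question}
T_\Pi:L^{p_1}(\R^d;X_1)\times\cdots\times L^{p_m}(\R^d;X_m)\to L^p(\R^d;Y),\qquad\frac1p=\sum_{j=1}^m\frac1{p_j},
\end{equation}
as soon as $X_1,\ldots,X_m$ and $Y$ are UMD spaces.

Di Plinio and Ou \cite{DO18} obtained bounds of this type for multipliers under an additional hypothesis, modelled on the Rademacher maximal function property of Hyt\"onen, McIntosh, and Portal \cite{HMP08}. For $m=2$, Di Plinio, Li, Martikainen, and Vuorinen \cite{DLMV20a, DLMV20b} proved that the UMD property alone is sufficient. For $m\geq3$ they require either a multilinear Rademacher maximal function condition \cite{DLMV20a}, or that the spaces form a \emph{UMD H\"older tuple} \cite{DLMV20b}, a recursive condition under which the spaces generated by partial products are again UMD. This covers pointwise products in UMD function spaces, for which see also \cite{LN22}, and composition in Schatten classes.

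All of these additional hypotheses involve the particular product $\Pi$. To our knowledge, it has remained open whether any such hypothesis is needed when $m\geq 3$.

\subsection{Main result}
In this paper we answer this question, and we identify the spaces for which \eqref{eq:question} holds for every $\Pi$.

Our starting point is the idea behind the theory of multilinear matrix weights of Kakaroumpas and Nieraeth \cite{KN24}. Instead of choosing a product, they let $T$ take values in the tensor product of the underlying spaces, through which every product factors. Their spaces are finite dimensional Hilbert spaces, but the definition is algebraic. We use it for Banach spaces, and we add one more factor $X_0$, which plays the role of $Y^*$. Write
\[
\Lambda_T(g_0,\ldots,g_m):=\int_{\R^d}T(g_1,\ldots,g_m)\,g_0\dd x.
\]
For any $(m+1)$-linear form $\Lambda$ and finite sums $f_j=\sum_kg_{j,k}x_{j,k}\in L^\infty_c(\R^d)\otimes X_j$ we put
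\begin{equation}\label{eq:extension}
\tL(\vec f):=\sum_{k_0,\ldots,k_m}\Lambda(g_{0,k_0},\ldots,g_{m,k_m})\bigotimes_{j=0}^mx_{j,k_j}\in\bigotimes_{j=0}^mX_j.
\end{equation}
If $X_0=Y^*$ and $\tau(x_0,\ldots,x_m):=\langle\Pi(x_1,\ldots,x_m),x_0\rangle$, then
\begin{equation}\label{eq:duality}
\tau\big(\tL_T(\vec f)\big)=\int_{\R^d}\langle T_\Pi(f_1,\ldots,f_m),f_0\rangle\dd x.
\end{equation}
Hence, to treat all products at once is to estimate $\tL_T(\vec f)$ in the projective tensor norm $\|\cdot\|_\pi$.

The answer is expressed through the \emph{cotype index}
\[
q(X):=\inf\{q\geq2:X\text{ has cotype }q\},
\]
which is finite for every UMD space. As a test operator we use the Coifman--Meyer multiplier $R$ with the symbol
\begin{equation}\label{eq:symbol}
\sigma(\xi_1,\ldots,\xi_m):=\frac{\sum_{j=0}^mj|\xi_j|^2}{\sum_{j=0}^m|\xi_j|^2},\qquad\xi_0:=-(\xi_1+\cdots+\xi_m).
\end{equation}

\begin{TheoremLetter}\label{thm:A}
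Let $m\geq3$, let $X_0,\ldots,X_m$ be infinite dimensional UMD spaces, and set $q_j:=q(X_j)$. Let $p_0,\ldots,p_m\in(1,\infty)$ satisfy $\sum_{j=0}^m\frac1{p_j}=1$. The following are equivalent:
\begin{enumerate}[(i)]
\item\label{it:A1} For every $m$-linear Calder\'on--Zygmund operator $T$ and every bounded $(m+1)$-linear form $\tau$ on $X_0\times\cdots\times X_m$ there is a $C>0$ such that
\[
\big|\tau\big(\tL_T(\vec f)\big)\big|\leq C\prod_{j=0}^m\|f_j\|_{L^{p_j}(\R^d;X_j)},\qquad f_j\in L^\infty_c(\R^d)\otimes X_j;
\]
\item\label{it:A2} The same holds for the single operator $T=R$ and every bounded $\tau$;
\item\label{it:A3} We have
\begin{equation}\label{eq:four}
\sum_{j\in J}\frac1{q_j}>1\quad\text{for every }J\subseteq\{0,\ldots,m\}\text{ with four elements.}
\end{equation}
\end{enumerate}
\end{TheoremLetter}

For $m\leq2$ the condition \eqref{eq:four} is empty, which agrees with the known linear and bilinear theorems. If all $X_j$ are equal to one space $X$, it says that $q(X)<4$, regardless of $m\geq3$. For infinite dimensional Lebesgue spaces and Schatten classes with exponent $1<r<\infty$ the cotype index is $\max\{r,2\}$, so the theorem settles all tuples of such spaces. If $X_1,\ldots,X_m$ are Hilbert spaces, then every UMD target is allowed. When \eqref{eq:four} fails, special products can still be admissible, as \cite{DLMV20b} shows. The proof of Theorem~\ref{thm:A} is completed in Section~\ref{sec:proofs}.

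\subsection{Quantitative bounds}
Both directions of Theorem~\ref{thm:A} come from more precise statements. Let
\[
M(g_0,\ldots,g_m)(x):=\sup_{Q\ni x}\prod_{j=0}^m\fint_Q|g_j|\dd y
\]
be the multilinear maximal operator of \cite{LOPTT09}, the supremum being over cubes. We write $\vec w\in A_{\vec p}$ if the weights $w_1,\ldots,w_m$ and $w:=\prod_jw_j$ satisfy
\[
\sup_Q\Big(\fint_Qw^p\dd x\Big)^{\frac1p}\prod_{j=1}^m\Big(\fint_Qw_j^{-p_j'}\dd x\Big)^{\frac1{p_j'}}<\infty.
\]

\begin{TheoremLetter}\label{thm:B}
Let $m\geq3$ and let $X_0,\ldots,X_m$ be UMD spaces of cotype $q_0,\ldots,q_m\in[2,\infty)$ satisfying \eqref{eq:four}. Let $T$ be an $m$-linear Calder\'on--Zygmund operator.
\begin{enumerate}[(a)]
\item\label{it:B1} For all $f_j\in L^\infty_c(\R^d)\otimes X_j$ we have
\[
\|\tL_T(\vec f)\|_\pi\lesssim\int_{\R^d}M(\|f_0\|,\ldots,\|f_m\|)\dd x.
\]
The constant depends only on $T$, $d$, $m$, the $q_j$, and the UMD and cotype constants of the spaces.
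\item\label{it:B2} Let $X_0=Y^*$ and let $\Pi:X_1\times\cdots\times X_m\to Y$ be bounded and $m$-linear. If $p_1,\ldots,p_m\in(1,\infty)$, $\frac1p=\sum_{j=1}^m\frac1{p_j}$, and $\vec w\in A_{\vec p}$, then
\[
\|wT_\Pi(f_1,\ldots,f_m)\|_{L^p(\R^d;Y)}\lesssim\prod_{j=1}^m\|w_jf_j\|_{L^{p_j}(\R^d;X_j)}.
\]
\end{enumerate}
\end{TheoremLetter}

Part \ref{it:B1} is a sparse bound, written in terms of the maximal operator. In the opposite direction, fix $p_0,\ldots,p_m$ as in Theorem~\ref{thm:A} and let $\mc C(X_0,\ldots,X_m)$ be the best constant in
\[
\|\tL_R(\vec f)\|_\pi\leq\mc C(X_0,\ldots,X_m)\prod_{j=0}^m\|f_j\|_{L^{p_j}(\R^d;X_j)}.
\]
We denote the discrete Hilbert transform by $(Hx)_k:=\sum_{l\neq k}x_l/(k-l)$.

\begin{TheoremLetter}\label{thm:C}
Let $m\geq3$.
\begin{enumerate}[(a)]
\item\label{it:C1} If $q_0,\ldots,q_m\in[2,\infty)$ do not satisfy \eqref{eq:four}, then $\mc C(\ell^{q_0}_n,\ldots,\ell^{q_m}_n)\gtrsim\log n$ for $n\geq8$.
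\item\label{it:C2} Let $m=3$. For the bounded trilinear map
\[
\Pi:\ell^4\times\ell^4\times\ell^4\to\ell^{4/3},\qquad\Pi(x,y,z):=x\cdot H(y\cdot z),
\]
the operator $R_\Pi$ does not satisfy \eqref{eq:question} for any $p_1,p_2,p_3\in(1,\infty)$ with $p>1$.
\end{enumerate}
\end{TheoremLetter}

The bounds in \cite{KN24} rest on convex body domination. Its constants grow with the dimension, and it is unavailable in infinite dimensions; see \cite{LL26, HLYY26}. We therefore use the tensor product in a different way, which also explains the number four. In a dyadic model of $T$, at least two of the functions enter through martingale differences and the others through averages. We split the tensor product accordingly. The first part is a predictable process, whose paths have finite $r$-variation for an $r$ given by the cotypes of two of the spaces. The second part is a tensor product of martingales. It is not a martingale, but its drift is produced only by interactions of at least two factors, so its regularity is given by the cotypes of two further spaces. Condition \eqref{eq:four} is Young's condition for integrating one part against the other.

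Several ingredients come from earlier work. Decoupling is used for dyadic shifts in \cite{HH16, DLMV20a, DLMV20b}, and the last two of these also separate the factors by random signs. Section~\ref{sec:young} combines Young's inequality \cite{Yo36} with the stopping times of L\'epingle \cite{Le76}, in the spirit of \cite{Le20, FZ23}. The passage to sparse bounds follows \cite{CDO18}. The counterexample rests on the unboundedness of triangular truncation, tested on the Hilbert matrix as in \cite{KP70}. The threshold $\frac1r+\frac1s>1$ for triangular truncation goes back to \cite{Be76}; see also \cite{CK01}.

\subsection{Organization}
The remaining sections are arranged as follows:
\begin{itemize}
\item Section~\ref{sec:prelim} fixes the notation and states the known results that we use.
\item Section~\ref{sec:young} contains a Young inequality for predictable processes in arbitrary normed spaces.
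\item In Section~\ref{sec:local} we deduce a local estimate for dyadic forms in the projective tensor norm. This is the main step.
\item In Section~\ref{sec:czo} we pass to Calder\'on--Zygmund operators and prove Theorem~\ref{thm:B}.
\item Section~\ref{sec:lower} is devoted to lower bounds and contains the proof of Theorem~\ref{thm:C}.
\item In Section~\ref{sec:proofs} we prove Theorem~\ref{thm:A}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
All spaces are over $\F=\R$ or $\F=\C$. When $\F=\R$, operators are assumed to preserve real-valued functions. We use the following conventions:
\begin{itemize}
\item Cubes have sides parallel to the axes, $\ell(Q)$ is the side length of $Q$, and $\langle f\rangle_Q:=\fint_Qf\dd x$.
\item $(\eps_k)$ is a sequence of independent uniform random signs.
\item $\ell^q_n$ is $\F^n$ with the $\ell^q$ norm, and $(e_k)$ is its standard basis.
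\item $A\lesssim B$ means $A\leq CB$ for a constant $C$. Subscripts, if present, list the parameters on which $C$ depends.
\end{itemize}

\subsection{Projective tensor products}
For normed spaces $X_1,\ldots,X_N$ and $z$ in their algebraic tensor product, we set
\[
\|z\|_\pi:=\inf\Big\{\sum_k\prod_{j=1}^N\|x_{j,k}\|:z=\sum_k\bigotimes_{j=1}^Nx_{j,k}\Big\}.
\]
The bounded $N$-linear forms $\tau$ make up the dual of this normed space, so $\|z\|_\pi=\sup_{\|\tau\|\leq1}|\tau(z)|$. The norm is unchanged if the factors are permuted or regrouped, and a tensor product of contractions is a contraction. An empty tensor product is $\F$. The definition \eqref{eq:extension} applies to forms in any number of variables, and does not depend on how the $f_j$ are represented.

\subsection{UMD spaces and cotype}
A Banach space $X$ has the \emph{UMD property} if $X$-valued martingale differences are unconditional in $L^u$ for some, equivalently all, $1<u<\infty$. It has \emph{cotype} $q\in[2,\infty)$ if
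\[
\Big(\sum_k\|x_k\|^q\Big)^{\frac1q}\lesssim\Big(\E\Big\|\sum_k\eps_kx_k\Big\|^2\Big)^{\frac12}
\]
for all finite sequences in $X$. In this case $L^2(\Omega;X)$ has cotype $q$ with the same constant, by Minkowski's inequality. We refer to \cite{HNVW16, HNVW17} for these notions, for the Kahane--Khintchine inequality and the contraction principle, and for the facts below.

If $X$ is UMD and has cotype $q$, then every finite $X$-valued martingale $(f_k)_{k=0}^n$ and all stopping times $\rho_1\leq\rho_2\leq\cdots\leq n$ satisfy
\begin{equation}\label{eq:mcotype}
\E\sum_i\|f_{\rho_{i+1}}-f_{\rho_i}\|^q\lesssim\E\|f_n\|^q.
\end{equation}
Indeed, one applies cotype pointwise and then removes the signs by the UMD property.

We also need the decoupling inequality \cite[Section~4.4]{HNVW16}. Let $\Gamma$ be a finite probability space, let $X$ be UMD, and let $1<u<\infty$. For $f:\Gamma^n\to X$, denote the martingale differences in the coordinate filtration by $d_k(\omega_{<k},\omega_k)$, where $\omega_{<k}:=(\omega_1,\ldots,\omega_{k-1})$. If $y\in\Gamma^n$ is an independent copy of $\omega$, then
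\begin{equation}\label{eq:decoupling}
\E_\omega\E_y\E_\eps\Big\|\sum_{k=1}^n\eps_kd_k(\omega_{<k},y_k)\Big\|^u\lesssim\E\|f\|^u,
\end{equation}
with a constant depending only on $u$ and the UMD constant of $X$.

The next lemma is a dual form of the Maurey--Pisier theorem.

\begin{lemma}\label{lem:MP}
Let $X$ be an infinite dimensional UMD space, let $q:=q(X)$, and let $n\geq1$. There is a contraction $P:X\to\ell^q_n$ such that every $y\in\ell^q_n$ equals $Px$ for some $x\in X$ with $\|x\|\leq2\|y\|$.
\end{lemma}

\begin{proof}
UMD spaces are reflexive and $K$-convex. By $K$-convexity, $X$ has cotype $t$ if and only if $X^*$ has type $t'$. Hence the supremum of the types of $X^*$ is $q'$. The Maurey--Pisier theorem \cite{MP76, Ma03} states that an infinite dimensional Banach space contains almost isometric copies of $\ell^t_n$ for all $n$, where $t$ is the supremum of its types. Thus, there is a linear map $V:\ell^{q'}_n\to X^*$ with $\frac12\|a\|\leq\|Va\|\leq\|a\|$. By the Hahn--Banach theorem, $P:=V^*$ has the stated properties.
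\end{proof}

\subsection{Multilinear Calder\'on--Zygmund operators}
An \emph{$m$-linear Calder\'on--Zygmund operator} is a bounded $m$-linear map $T:L^{m+1}(\R^d)^m\to L^{(m+1)/m}(\R^d)$ such that
\[
T(g_1,\ldots,g_m)(x_0)=\int_{(\R^d)^m}\mathsf K(x_0,\ldots,x_m)\prod_{j=1}^mg_j(x_j)\dd x_1\cdots\mathrm{d}x_m
\]
for $g_j\in L^\infty_c(\R^d)$ and a.e.\ $x_0\notin\bigcap_j\operatorname{supp}g_j$. Writing $\varrho(x):=\sum_{j=1}^m|x_0-x_j|$, we require for some $0<\delta\leq1$ that
\[
|\mathsf K(x)|\lesssim\varrho(x)^{-md},\qquad|\mathsf K(x)-\mathsf K(x')|\lesssim|x_j-x_j'|^\delta\varrho(x)^{-md-\delta}
\]
whenever $x$ and $x'$ differ only in the entry $j\in\{0,\ldots,m\}$ and $|x_j-x_j'|\leq\frac12\max_k|x_j-x_k|$. The form $\Lambda_T$ is then bounded on $\prod_{j=0}^mL^{p_j}(\R^d)$ for all $p_j$ as in Theorem~\ref{thm:A}. The symbol \eqref{eq:symbol} is real, even, homogeneous of degree zero, and smooth away from the origin, so $R$ is such an operator. See \cite{CM78, GT02} for these facts.

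Let $\mc D$ be a dyadic grid. For $Q\in\mc D$, let $h_Q$ denote one of the $L^2$-normalized cancellative Haar functions of $Q$, and let $h_Q^0:=|Q|^{-1/2}\ind_Q$. A \emph{shift} of complexity $\vec k=(k_0,\ldots,k_m)$ is a form $\sum_{K\in\mc D}\Lambda_K$ with
\begin{equation}\label{eq:shift}
\Lambda_K(\vec g)=\sum_{Q_0,\ldots,Q_m}c_{K,\vec Q}\prod_{j=0}^m\langle g_j,\widetilde h_{Q_j}\rangle,\qquad|c_{K,\vec Q}|\leq|K|^{-m}\prod_{j=0}^m|Q_j|^{\frac12}.
\end{equation}
Here $Q_j$ runs over the dyadic subcubes of $K$ of side length $2^{-k_j}\ell(K)$. For two fixed indices $j$ we have $\widetilde h_{Q_j}=h_{Q_j}$, and for the others $\widetilde h_{Q_j}=h^0_{Q_j}$. A \emph{paraproduct} is a form $\sum_{K\in\mc D}\Lambda_K$ with
\begin{equation}\label{eq:para}
\Lambda_K(\vec g)=c_K\langle g_{j_0},h_K\rangle\prod_{j\neq j_0}\langle g_j\rangle_K,\qquad\sum_{K\subseteq Q}|c_K|^2\leq|Q|\quad\text{for all }Q\in\mc D,
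\end{equation}
where $j_0$ is a fixed index. Both series converge absolutely for $g_j\in L^\infty_c(\R^d)$. We use the following multilinear version of the representation theorem of \cite{Hy12}.

\begin{theorem}[\cite{LMOV19, DLMV20a}; see also \cite{DLMV20b}]\label{thm:rep}
Let $T$ be an $m$-linear Calder\'on--Zygmund operator. There are a constant $C_T$, an integer $i_0$, and a random dyadic grid $\mc D_\theta$ such that
\[
\Lambda_T(\vec g)=C_T\,\E_\theta\sum_{k_0,\ldots,k_m\geq0}\sum_{i=1}^{i_0}2^{-\frac\delta2\max_jk_j}\Lambda^{\vec k}_{\theta,i}(\vec g)
\]
for all $g_j\in L^\infty_c(\R^d)$. Each $\Lambda^{\vec k}_{\theta,i}$ is a shift of complexity $\vec k$ on $\mc D_\theta$ or, if $\vec k=0$, possibly a paraproduct.
\end{theorem}

When $\F=\R$, we can take real parts and assume that all coefficients are real.

\section{A Young inequality for predictable processes}\label{sec:young}

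In this section we work on a finite probability space with a filtration $(\mc A_k)_{k=0}^n$. For a stopping time $\rho$, we write $\E_\rho$ for the conditional expectation with respect to $\mc A_\rho$. We call $(S_k)_{k=0}^n$ \emph{predictable} if $S_0=0$ and $S_k$ is $\mc A_{k-1}$-measurable for $k\geq1$. Its pathwise $r$-variation is
\[
V_r(S):=\sup_{t_0<t_1<\cdots}\Big(\sum_i\|S_{t_i}-S_{t_{i-1}}\|^r\Big)^{\frac1r}.
\]

No geometric assumption is made on the spaces in the following result. This matters, since projective tensor products of UMD spaces are in general not UMD.

\begin{proposition}\label{prop:young}
Let $r,s\in[1,\infty)$ satisfy $\frac1r+\frac1s>1$, and let $\mc X$, $\mc Y$ be normed spaces. Let $S$ be a predictable $\mc X$-valued process with $\E V_r(S)^r\leq1$. Let $G$ be an adapted $\mc Y$-valued process such that $\|G_k\|\leq1$ for all $k$ and
\begin{equation}\label{eq:drift}
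\E\sum_i\big\|\E_{\rho_i}(G_{\rho_{i+1}}-G_{\rho_i})\big\|^s\leq1
\end{equation}
for all stopping times $\rho_1\leq\rho_2\leq\cdots\leq n$. Then
\[
\Big\|\E\sum_{k=1}^n(S_k-S_{k-1})\otimes G_{k-1}\Big\|_\pi\lesssim_{r,s}1.
\]
\end{proposition}

\begin{proof}
For a predictable process $U$, put $I(U):=\E\sum_{k=1}^n(U_k-U_{k-1})\otimes G_{k-1}$. Given $\lambda>0$, define $S^\lambda_0:=0$ and
\[
S^\lambda_k:=\begin{cases}S^\lambda_{k-1}&\text{if }\|S_k-S^\lambda_{k-1}\|\leq\lambda,\\ S_k&\text{otherwise.}\end{cases}
\]
Then $S^\lambda$ is predictable and $\|S_k-S^\lambda_k\|\leq\lambda$. The nonzero jumps of $S^\lambda$ have norm greater than $\lambda$, and they are increments of $S$ over consecutive intervals. In particular, there are at most $\lambda^{-r}V_r(S)^r$ of them. With $U^\nu:=S^{2^{-\nu}}-S^{2^{-\nu+1}}$ we have
\[
I(S)=I(S^1)+\sum_{\nu=1}^\infty I(U^\nu).
\]
The nonzero jumps of $S^1$ have norm greater than $1$, so
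\[
\|I(S^1)\|_\pi\leq\E\sum_{k=1}^n\|S^1_k-S^1_{k-1}\|^r\leq\E V_r(S)^r\leq1.
\]

Fix $\nu\geq1$ and write $U:=U^\nu$. Then $\|U_k\|\leq3\cdot2^{-\nu}$, and the number $D$ of nonzero jumps of $U$ satisfies $\E D\leq2^{\nu r+1}$. Summation by parts gives
\[
I(U)=\E(U_n\otimes G_n)-\E\sum_{k=1}^nU_k\otimes(G_k-G_{k-1}),
\]
and the first term has norm at most $3\cdot2^{-\nu}$. Let $\rho_1<\cdots<\rho_D$ be the indices $k\in\{0,\ldots,n-1\}$ with $U_{k+1}\neq U_k$, and put $\rho_i:=n$ for $i>D$. These are stopping times, because $U$ is predictable. Moreover, $\{i\leq D\}=\{\rho_i<n\}$, and $\ind_{\{i\leq D\}}U_{\rho_i+1}$ is $\mc A_{\rho_i}$-measurable. Since $U_k=0$ for $k\leq\rho_1$ and $U_k=U_{\rho_i+1}$ for $\rho_i<k\leq\rho_{i+1}$, we get
\[
\E\sum_{k=1}^nU_k\otimes(G_k-G_{k-1})=\E\sum_{i=1}^DU_{\rho_i+1}\otimes\E_{\rho_i}(G_{\rho_{i+1}}-G_{\rho_i}).
\]
By H\"older's inequality and \eqref{eq:drift}, the norm of this is at most
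\[
3\cdot2^{-\nu}(\E D)^{1-\frac1s}\leq6\cdot2^{-\nu(1-r(1-\frac1s))}.
\]
Our assumption on the exponents says that $r(1-\frac1s)<1$, so we can sum over $\nu$.
\end{proof}

\section{Dyadic forms in the projective tensor product}\label{sec:local}

Let $\mc D$ be a dyadic grid and let $\kappa\geq1$ be an integer. We split $\mc D$ into $\kappa$ \emph{subgrids} according to the value of $\log_2\ell(K)$ modulo $\kappa$. Let $\mc D'$ be one of them. The \emph{children} of $K\in\mc D'$ are the cubes of $\mc D'$ in $K$ with side length $2^{-\kappa}\ell(K)$. We write $\mc D'(Q)$ for the cubes of $\mc D'$ contained in $Q$.

\begin{definition}\label{def:basic}
Let $N\geq2$. A \emph{basic family} on $\mc D'$ is a family of $N$-linear forms
\[
\Lambda_K(g_1,\ldots,g_N)=|K|\fint_{K^N}a_K(x_1,\ldots,x_N)\prod_{j=1}^Ng_j(x_j)\dd x,\qquad K\in\mc D',
\]
where $|a_K|\leq1$, the function $a_K$ is constant on products of children of $K$, and $a_K$ has mean zero in each of the variables $x_1$ and $x_2$ separately.
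\end{definition}

The goal of this section is the following local estimate.

\begin{proposition}\label{prop:local}
Let $X_1,\ldots,X_N$ be UMD spaces of cotype $q_1,\ldots,q_N\in[2,\infty)$, and suppose that
\begin{equation}\label{eq:fourlocal}
\frac1{q_1}+\frac1{q_2}+\frac1{q_i}+\frac1{q_j}>1\quad\text{for all }3\leq i<j\leq N.
\end{equation}
Define $\frac1r:=\frac1{q_1}+\frac1{q_2}$ and $u:=rN$. For every basic family, every $Q\in\mc D'$, every finite $\mc F\subseteq\mc D'(Q)$, and all $f_j\in L^\infty(Q)\otimes X_j$, we have
\[
\Big\|\sum_{K\in\mc F}\tL_K(\vec f)\Big\|_\pi\lesssim|Q|\,\langle\|f_1\|^u\rangle_Q^{\frac1u}\prod_{j=2}^N\|f_j\|_{L^\infty(Q;X_j)}.
\]
The constant depends only on $N$, the $q_j$, and the UMD and cotype constants. In particular, it does not depend on $\kappa$.
\end{proposition}

We first put the left-hand side in the form of Proposition~\ref{prop:young}. By homogeneity, we may assume that $\langle\|f_1\|^u\rangle_Q\leq1$ and $\|f_j\|_\infty\leq1$ for $j\geq2$. Note that $r\geq1$ and $u\geq2$.

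Let $\Gamma$ be the set of the $2^{\kappa d}$ possible positions of a child in its parent, with the uniform probability. The $k$-th generation descendants of $Q$ in $\mc D'$ are then labelled by $\Gamma^k$. Choose $n$ so that all cubes of $\mc F$ belong to generations less than $n$. We may replace each $f_j$ by its averages over the $n$-th generation, and so regard it as a function of $\omega\in\Gamma^n$. Let $f_{j,k}$ be the associated martingale in the coordinate filtration, and write $d_{j,k}:=f_{j,k}-f_{j,k-1}$. If the cube $K$ has the label $\omega_{<k}$, then $a_K$ is a function on $\Gamma^N$, which we denote by $a_k(\omega_{<k},\cdot)$. We replace it by $0$ if $K\notin\mc F$. In this notation,
\[
\frac1{|Q|}\sum_{K\in\mc F}\tL_K(\vec f)=\E_\omega\sum_{k=1}^n\E_{z\in\Gamma^N}\Big[a_k(\omega_{<k},z)\bigotimes_{j=1}^Nf_{j,k}(\omega_{<k},z_j)\Big].
\]
Insert $f_{j,k}(\omega_{<k},z_j)=f_{j,k-1}(\omega_{<k})+d_{j,k}(\omega_{<k},z_j)$ and expand. The terms containing $f_{1,k-1}$ or $f_{2,k-1}$ vanish by the cancellation of $a_K$. Up to the order of the factors, we obtain
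\begin{equation}\label{eq:split}
\frac1{|Q|}\sum_{K\in\mc F}\tL_K(\vec f)=\sum_{\{1,2\}\subseteq A\subseteq\{1,\ldots,N\}}\E\sum_{k=1}^n(S^A_k-S^A_{k-1})\otimes G^A_{k-1},
\end{equation}
where
\[
S^A_k:=\sum_{l=1}^k\E_{z\in\Gamma^N}\Big[a_l(\omega_{<l},z)\bigotimes_{j\in A}d_{j,l}(\omega_{<l},z_j)\Big],\qquad G^A_k:=\bigotimes_{j\notin A}f_{j,k}.
\]
The process $S^A$ is predictable, and $G^A$ is adapted with $\|G^A_k\|_\pi\leq1$. We fix $A$, drop it from the notation, and use the projective norm on both partial tensor products. The next two lemmas verify the remaining hypotheses of Proposition~\ref{prop:young}.

\begin{lemma}\label{lem:variation}
We have $\E V_r(S)^r\lesssim1$.
\end{lemma}

\begin{proof}
For $I\subseteq\{1,\ldots,n\}$ and $j\in A$, define a function of $\omega$ by
\[
\gamma_j(I):=\Big(\E_{y\in\Gamma^n}\E_\eps\Big\|\sum_{k\in I}\eps_kd_{j,k}(\omega_{<k},y_k)\Big\|^2\Big)^{\frac12},
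\]
and set $\gamma_j:=\gamma_j(\{1,\ldots,n\})$. Until the last step of the proof, $\omega$ is fixed. We claim that
\begin{equation}\label{eq:increment}
\Big\|\sum_{k\in I}(S_k-S_{k-1})\Big\|_\pi\lesssim\prod_{j\in A}\gamma_j(I).
\end{equation}

Let $y^1,\ldots,y^N$ be independent uniform points of $\Gamma^n$. For $j\in A\setminus\{1\}$, let $(\eps^j_k)_k$ be independent sequences of random signs, and put $\eps^1_k:=\prod_{j\in A\setminus\{1\}}\eps^j_k$. As $2\in A$, the sequence $(\eps^1_k)_k$ also consists of independent uniform signs. The expectation $\E_\eps\prod_{j\in A}\eps^j_{k_j}$ is $1$ if all $k_j$ coincide, and $0$ otherwise. Writing $\alpha_k:=a_k(\omega_{<k},y^1_k,\ldots,y^N_k)$, we therefore have
\[
\sum_{k\in I}(S_k-S_{k-1})=\E_{y}\E_\eps\Big[\Big(\sum_{k\in I}\eps^1_k\alpha_kd_{1,k}(\omega_{<k},y^1_k)\Big)\otimes\bigotimes_{j\in A\setminus\{1\}}\Big(\sum_{k\in I}\eps^j_kd_{j,k}(\omega_{<k},y^j_k)\Big)\Big].
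\]
For fixed $y^1,\ldots,y^N$, we use H\"older's inequality in $\eps$, then the Kahane--Khintchine inequality, and then the contraction principle to remove the $\alpha_k$. This bounds the norm of the inner expectation by a constant times
\[
\prod_{j\in A}\Big(\E_\eps\Big\|\sum_{k\in I}\eps_kd_{j,k}(\omega_{<k},y^j_k)\Big\|^2\Big)^{\frac12}.
\]
The factors are independent, so taking the expectation in $y$ and using Jensen's inequality proves \eqref{eq:increment}.

Now let $I_1,I_2,\ldots$ be disjoint intervals of integers. The sums defining $\gamma_j(I_i)$ are elements of $L^2(\Gamma^n\times\{\pm1\}^n;X_j)$, and multiplying them by signs does not change their joint distribution. This space has cotype $q_j$, so
\[
\Big(\sum_i\gamma_j(I_i)^{q_j}\Big)^{\frac1{q_j}}\lesssim\gamma_j\Big(\bigcup_iI_i\Big)\leq\gamma_j,
\]
where the last step is the contraction principle. We use this for $j=1,2$, and the bound $\gamma_j(I_i)\leq\gamma_j$ for the other $j\in A$. By \eqref{eq:increment} and H\"older's inequality,
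\[
\Big(\sum_i\Big\|\sum_{k\in I_i}(S_k-S_{k-1})\Big\|_\pi^r\Big)^{\frac1r}\lesssim\prod_{j\in A}\gamma_j.
\]
Since $\omega$ was fixed and the intervals were arbitrary, $V_r(S)\lesssim\prod_{j\in A}\gamma_j$ pointwise. Finally, Jensen's inequality and \eqref{eq:decoupling} give $\E\gamma_j^u\lesssim\E\|f_j\|^u\leq1$. As $r|A|\leq u$, H\"older's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:drift}
There is an $s\in[1,\infty)$ with $\frac1r+\frac1s>1$, depending only on $A$ and the $q_j$, such that
\[
\E\sum_\nu\big\|\E_{\rho_\nu}(G_{\rho_{\nu+1}}-G_{\rho_\nu})\big\|_\pi^s\lesssim1
\]
for all stopping times $\rho_1\leq\rho_2\leq\cdots\leq n$.
\end{lemma}

\begin{proof}
If at most one index lies outside $A$, then $G$ is a martingale and we take $s=1$. Otherwise, for distinct $i,j\notin A$ put $\frac1{s_{ij}}:=\frac1{q_i}+\frac1{q_j}$, and let $s$ be the largest of the $s_{ij}$. Then $s\geq1$, and $\frac1r+\frac1s>1$ by \eqref{eq:fourlocal}.

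Write $\Delta_{j,\nu}:=f_{j,\rho_{\nu+1}}-f_{j,\rho_\nu}$, so that $\|\Delta_{j,\nu}\|\leq2$ for $j\notin A$. Up to the order of the factors,
\[
G_{\rho_{\nu+1}}-G_{\rho_\nu}=\sum_{\varnothing\neq B\subseteq A^c}\Big(\bigotimes_{j\in B}\Delta_{j,\nu}\Big)\otimes\Big(\bigotimes_{j\in A^c\setminus B}f_{j,\rho_\nu}\Big).
\]
The terms with $|B|=1$ have conditional expectation zero. In each other term we keep two of the increments and bound the remaining factors by $2$. By Jensen's inequality,
\[
\E\big\|\E_{\rho_\nu}(G_{\rho_{\nu+1}}-G_{\rho_\nu})\big\|_\pi^s\lesssim\sum_{\substack{i,j\notin A\\ i<j}}\E\big(\|\Delta_{i,\nu}\|\|\Delta_{j,\nu}\|\big)^s.
\]
The increments are bounded and $s\geq s_{ij}$, so
\[
\big(\|\Delta_{i,\nu}\|\|\Delta_{j,\nu}\|\big)^s\lesssim\big(\|\Delta_{i,\nu}\|\|\Delta_{j,\nu}\|\big)^{s_{ij}}\leq\|\Delta_{i,\nu}\|^{q_i}+\|\Delta_{j,\nu}\|^{q_j}.
\]
It remains to sum over $\nu$ and to apply \eqref{eq:mcotype}.
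\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By Lemmas~\ref{lem:variation} and~\ref{lem:drift}, fixed multiples of $S^A$ and $G^A$ satisfy the hypotheses of Proposition~\ref{prop:young}. Hence each of the $2^{N-2}$ terms in \eqref{eq:split} has projective norm $\lesssim1$.
\end{proof}

\section{Bounds for multilinear Calder\'on--Zygmund operators}\label{sec:czo}

Throughout this section, $m$ and $X_0,\ldots,X_m$ are as in Theorem~\ref{thm:B}. For $f_j\in L^\infty_c(\R^d)\otimes X_j$ we abbreviate
\[
\mc M(\vec f):=\int_{\R^d}M(\|f_0\|,\ldots,\|f_m\|)\dd x.
\]

\subsection{Shifts and paraproducts}

\begin{proposition}\label{prop:model}
If $\Lambda$ is a shift of complexity $\vec k$, then $\|\tL(\vec f)\|_\pi\lesssim(1+\max_jk_j)\mc M(\vec f)$. If $\Lambda$ is a paraproduct, then $\|\tL(\vec f)\|_\pi\lesssim\mc M(\vec f)$. The constants do not depend on the grid, the coefficients, or $\vec k$.
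\end{proposition}

We will deduce this from Proposition~\ref{prop:local} and a stopping time argument in the style of \cite{CDO18}.

\begin{lemma}\label{lem:sparse}
Let $\mc D'$ be a subgrid of $\mc D$, and let $(\Lambda_K)_{K\in\mc D'}$ be $(m+1)$-linear forms with the following properties:
\begin{enumerate}[(a)]
\item\label{it:s1} $\Lambda_K(\vec g)$ depends only on the averages of the $g_j$ over the children of $K$;
\item\label{it:s2} $\|\tL_K(\vec f)\|_\pi\leq|K|\prod_{j=0}^m\langle\|f_j\|\rangle_K$;
\item\label{it:s3} $\|\sum_{K\in\mc F}\tL_K(\vec f)\|_\pi\leq C_0|Q|\prod_{j=0}^m\|f_j\|_\infty$ for all $Q\in\mc D'$ and finite $\mc F\subseteq\mc D'(Q)$.
\end{enumerate}
Then $\|\sum_{K\in\mc F}\tL_K(\vec f)\|_\pi\lesssim_{d,m}(1+C_0)\mc M(\vec f)$ for every finite $\mc F\subseteq\mc D'$.
\end{lemma}

\begin{proof}
Summing over the maximal cubes of $\mc F$, we see that \ref{it:s3} holds for all $Q\in\mc D$. Fix $Q\in\mc D$ and put $\lambda_j:=\langle\|f_j\|\rangle_Q$. Let $\mc L(Q)$ consist of the maximal cubes $L\in\mc D$ in $Q$ for which $\langle\|f_j\|\rangle_L>2(m+1)\lambda_j$ for some $j$. Their total measure is at most $\frac12|Q|$. Let $\mc F(Q)$ be the set of $K\in\mc F$ that lie in $Q$ but in no $L\in\mc L(Q)$. We claim that
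\begin{equation}\label{eq:step}
\Big\|\sum_{K\in\mc F(Q)}\tL_K(\vec f)\Big\|_\pi\lesssim_{d,m}(1+C_0)|Q|\prod_{j=0}^m\lambda_j.
\end{equation}

Decompose $f_j\ind_Q=v_j+b_j$, where
\[
b_j:=\sum_{L\in\mc L(Q)}b_{j,L},\qquad b_{j,L}:=(f_j-\langle f_j\rangle_L)\ind_L.
\]
Then $\|v_j\|_\infty\lesssim_{d,m}\lambda_j$ and $\sum_L\|b_{j,L}\|_{L^1}\leq2|Q|\lambda_j$. Also, $\langle\|f_j\|\rangle_K\lesssim_m\lambda_j$ for $K\in\mc F(Q)$. We write
\[
\tL_K(\vec f)=\tL_K(\vec v)+\sum_{j=0}^m\tL_K(v_0,\ldots,v_{j-1},b_j,f_{j+1},\ldots,f_m).
\]
The sum over $K\in\mc F(Q)$ of the first term is controlled by \ref{it:s3}. For the others, note that a cube $L\in\mc L(Q)$ meeting $K\in\mc F(Q)$ is strictly contained in $K$. If $L$ lies in a child of $K$, then $b_{j,L}$ does not contribute, by \ref{it:s1}. Hence $b_{j,L}$ contributes only if $L\subseteq K$ and $\ell(L)<\ell(K)<2^\kappa\ell(L)$. For each $L$, this happens for at most one $K\in\mc D'$. By \ref{it:s2}, the total contribution of $b_j$ is thus at most a constant times $\sum_L\|b_{j,L}\|_{L^1}\prod_{i\neq j}\lambda_i$. This proves \eqref{eq:step}.

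Start with the maximal cubes of $\mc F$ and pass repeatedly from $Q$ to the cubes of $\mc L(Q)$. Let $\mc S$ be the resulting collection. The families $\mc F(Q)$, $Q\in\mc S$, partition $\mc F$. The sets $E_Q:=Q\setminus\bigcup_{L\in\mc L(Q)}L$ are pairwise disjoint and satisfy $|E_Q|\geq\frac12|Q|$. Therefore
\[
\sum_{Q\in\mc S}|Q|\prod_{j=0}^m\langle\|f_j\|\rangle_Q\leq2\sum_{Q\in\mc S}\int_{E_Q}M(\|f_0\|,\ldots,\|f_m\|)\dd x\leq2\mc M(\vec f),
\]
and the lemma follows from \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
By absolute convergence, it suffices to consider sums over finitely many cubes $K$.

For a shift, put $\kappa:=1+\max_jk_j$. The form \eqref{eq:shift} is as in Definition~\ref{def:basic}, with $N=m+1$ and
\[
a_K(x_0,\ldots,x_m)=|K|^m\sum_{Q_0,\ldots,Q_m}c_{K,\vec Q}\prod_{j=0}^m\widetilde h_{Q_j}(x_j),
\]
once the two cancellative variables are listed first. Indeed, $|a_K|\leq1$ because only one tuple $\vec Q$ contributes at each point. On each of the $\kappa$ subgrids, properties \ref{it:s1} and \ref{it:s2} of Lemma~\ref{lem:sparse} are then clear. Property \ref{it:s3} follows from Proposition~\ref{prop:local}, since \eqref{eq:four} implies \eqref{eq:fourlocal}. Adding up the $\kappa$ estimates gives the bound for shifts.

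For a paraproduct, take $\kappa=1$. Property \ref{it:s1} is clear, and \ref{it:s2} follows from $|c_K|\leq|K|^{1/2}$. To check \ref{it:s3}, let $\mc F$ be a finite family of dyadic subcubes of $Q$, and set $b:=\sum_{K\in\mc F}c_Kh_K$. By \eqref{eq:para} and the dyadic John--Nirenberg inequality, $\langle|b|^u\rangle_Q\lesssim_{d,u}1$ for every $u<\infty$. Consider the basic family with $N=m+2$ and $a_K(x)=|K|h_K(x_1)h_K(x_2)$. For $K\in\mc F$, its value at $(b,g_{j_0},(g_j)_{j\neq j_0})$ is exactly \eqref{eq:para}. We apply Proposition~\ref{prop:local} to it, the first space being $\F$, which has cotype $2$. Condition \eqref{eq:fourlocal} now reads
\[
\frac12+\frac1{q_{j_0}}+\frac1{q_i}+\frac1{q_j}>1\quad\text{for distinct }i,j\neq j_0.
\]
Since $m\geq3$, there is an index $l\notin\{j_0,i,j\}$. As $\frac12\geq\frac1{q_l}$, the condition follows from \eqref{eq:four}. Thus \ref{it:s3} holds, and Lemma~\ref{lem:sparse} applies.
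\end{proof}

\subsection{Sparse and weighted bounds}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The extension \eqref{eq:extension} involves only finite sums, so the identity of Theorem~\ref{thm:rep} also holds for the extended forms. By Proposition~\ref{prop:model},
\[
\|\tL_T(\vec f)\|_\pi\lesssim\sum_{k_0,\ldots,k_m\geq0}2^{-\frac\delta2\max_jk_j}\big(1+\max_jk_j\big)\mc M(\vec f)\lesssim\mc M(\vec f),
\]
which proves \ref{it:B1}.

For \ref{it:B2}, put $F:=T_\Pi(f_1,\ldots,f_m)$ and let $0\leq g\in L^\infty_c(\R^d)$. Since $F$ takes values in a finite dimensional subspace of $Y$, there is an $f_0\in L^\infty_c(\R^d)\otimes Y^*$ with $\|f_0\|\leq g$ and $\langle F,f_0\rangle\geq\frac12\|F\|g$. By \eqref{eq:duality} and \ref{it:B1},
\[
\int_{\R^d}\|F\|g\dd x\lesssim\int_{\R^d}M(g,\|f_1\|,\ldots,\|f_m\|)\dd x.
\]
Suppose first that $p>1$. If $\vec w\in A_{\vec p}$, then $(w^{-1},w_1,\ldots,w_m)\in A_{(p',p_1,\ldots,p_m)}$, and the product of these $m+1$ weights is $1$. The weighted bound for $M$ in \cite{LOPTT09} therefore estimates the last integral by a constant times $\|gw^{-1}\|_{L^{p'}}\prod_j\|w_jf_j\|_{L^{p_j}}$. This proves \ref{it:B2} for $p>1$. By the extrapolation theorem of \cite{LMO20} (see also \cite{Ni19}), an inequality of this form that holds for one $\vec p\in(1,\infty)^m$ and all $\vec w\in A_{\vec p}$ holds for all $\vec p\in(1,\infty)^m$ and $\vec w\in A_{\vec p}$. We apply it to the tuples $(\|F\|,\|f_1\|,\ldots,\|f_m\|)$.
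\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $p_0,\ldots,p_m$ are fixed as in Theorem~\ref{thm:A}. The form $\Lambda_R$ is continuous on $\prod_jL^{p_j}(\R^d)$. Hence, for finite dimensional spaces, the constant $\mc C$ is the same whether we test on simple functions of bounded support or on all functions in $L^{p_j}$.

\subsection{Sequence spaces}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose indices $j_1<j_2<j_3<j_4$ for which \eqref{eq:four} fails, let $J$ be the set of these, and put
\[
\frac1r:=\frac1{q_{j_1}}+\frac1{q_{j_2}},\qquad\frac1s:=\frac1{q_{j_3}}+\frac1{q_{j_4}}.
\]
Then $\frac1r+\frac1s\leq1$, so $1<r<\infty$ and $s\geq r'$. For $x_j=(x_{j,k})_{k=1}^n\in\ell^{q_j}_n$, define
\[
\tau(x_0,\ldots,x_m):=\Big(\prod_{j\notin J}x_{j,1}\Big)\sum_{k\neq l}\frac{x_{j_1,k}\,x_{j_2,k}\,x_{j_3,l}\,x_{j_4,l}}{k-l}.
\]
By the theorem of M.~Riesz, $H$ is bounded on $\ell^{r'}$. With H\"older's inequality, this bounds the double sum by a constant times
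\[
\|x_{j_1}x_{j_2}\|_{\ell^r}\|x_{j_3}x_{j_4}\|_{\ell^{r'}}\leq n^{\frac1{r'}-\frac1s}\prod_{j\in J}\|x_j\|_{\ell^{q_j}}.
\]
Hence,
\begin{equation}\label{eq:taunorm}
\|\tau\|\lesssim_rn^{1-\frac1r-\frac1s}.
\end{equation}

Fix a nonzero Schwartz function $\varphi\geq0$ with compactly supported Fourier transform. For a large parameter $t$, put $\varphi_k(x):=\varphi(x)\cos(2\pi t^kx^1)$, where $x^1$ is the first coordinate of $x$. Define
\[
f_{j_1}=f_{j_2}=f_{j_3}=f_{j_4}:=\sum_{k=1}^n\varphi_ke_k,\qquad f_j:=\varphi e_1\quad\text{for }j\notin J.
\]
Uniformly in $t$, we have
\begin{equation}\label{eq:fnorm}
\prod_{j=0}^m\|f_j\|_{L^{p_j}(\R^d;\ell^{q_j}_n)}\lesssim n^{\frac1r+\frac1s}.
\end{equation}
Moreover, $\tau(\tL_R(\vec f))=\sum_{k\neq l}\beta_{kl}/(k-l)$. Here $\beta_{kl}$ is the value of
\[
\Lambda_R(\vec g)=\int_{(\R^d)^m}\sigma(\xi_1,\ldots,\xi_m)\prod_{j=0}^m\widehat g_j(\xi_j)\dd\xi_1\cdots\mathrm{d}\xi_m,\qquad\xi_0=-\sum_{j=1}^m\xi_j,
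\]
at $g_{j_1}=g_{j_2}=\varphi_k$, $g_{j_3}=g_{j_4}=\varphi_l$, and $g_j=\varphi$ for $j\notin J$.

Let $k\neq l$. Expanding the four cosines gives sixteen terms, each with coefficient $\frac1{16}$. For large $t$, a term vanishes unless $\pm t^k\pm t^k\pm t^l\pm t^l=0$ for its choice of signs. This leaves the four terms in which the signs are opposite within each pair. On the support of such a term,
\[
|\xi_{j_1}|,|\xi_{j_2}|=t^k+O(1),\qquad|\xi_{j_3}|,|\xi_{j_4}|=t^l+O(1),\qquad|\xi_j|=O(1)\quad\text{for }j\notin J.
\]
So, as $t\to\infty$, the symbol converges there uniformly to $\frac12(j_1+j_2)$ if $k>l$, and to $\frac12(j_3+j_4)$ if $k<l$. With $c:=\frac18\int\varphi^{m+1}\dd x>0$, it follows that
\[
\lim_{t\to\infty}\beta_{kl}=\begin{cases}c(j_1+j_2)&\text{if }k>l,\\ c(j_3+j_4)&\text{if }k<l.\end{cases}
\]
Consequently,
\begin{equation}\label{eq:log}
\lim_{t\to\infty}\big|\tau(\tL_R(\vec f))\big|=c(j_3+j_4-j_1-j_2)\sum_{1\leq l<k\leq n}\frac1{k-l}\geq cn(\log n-1).
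\end{equation}
Comparing this with \eqref{eq:taunorm} and \eqref{eq:fnorm} proves \ref{it:C1}.

For \ref{it:C2}, the map $\Pi$ is bounded by H\"older's inequality and the boundedness of $H$ on $\ell^2$. Take $p_0=p'$, $J=\{0,1,2,3\}$, and $q_j=4$. For every $n$, the form $\tau$ above is then the restriction of $\langle\Pi(x_1,x_2,x_3),x_0\rangle$ to the first $n$ coordinates. If $R_\Pi$ were bounded, then \eqref{eq:duality} and \eqref{eq:fnorm} would give $|\tau(\tL_R(\vec f))|\lesssim n$ uniformly in $n$ and $t$. This contradicts \eqref{eq:log}.
\end{proof}

\subsection{General spaces}
The projective norm behaves well under quotient maps. This allows us to transfer the example to arbitrary UMD spaces without any loss in the exponents.

\begin{proposition}\label{prop:transfer}
Let $X_0,\ldots,X_m$ be infinite dimensional UMD spaces and let $q_j:=q(X_j)$. For all $n\geq1$ we have
\[
\mc C(\ell^{q_0}_n,\ldots,\ell^{q_m}_n)\leq2^{m+1}\mc C(X_0,\ldots,X_m).
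\]
\end{proposition}

\begin{proof}
Let $P_j:X_j\to\ell^{q_j}_n$ be the contractions from Lemma~\ref{lem:MP}, and let $F_j$ be $\ell^{q_j}_n$-valued simple functions of bounded support. Lifting the finitely many values of $F_j$, we find $f_j\in L^\infty_c(\R^d)\otimes X_j$ with $P_jf_j=F_j$ and $\|f_j(x)\|\leq2\|F_j(x)\|$ for all $x$. By \eqref{eq:extension}, we have $\tL_R(\vec F)=\big(\bigotimes_jP_j\big)\tL_R(\vec f)$. Hence,
\[
\|\tL_R(\vec F)\|_\pi\leq\|\tL_R(\vec f)\|_\pi\leq2^{m+1}\mc C(X_0,\ldots,X_m)\prod_{j=0}^m\|F_j\|_{L^{p_j}(\R^d;\ell^{q_j}_n)}.\qedhere
\]
\end{proof}

\section{Proof of the main result}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume \ref{it:A3}. The space $X_j$ has cotype $q_j+\eta$ for every $\eta>0$, and these exponents still satisfy \eqref{eq:four} when $\eta$ is small. So Theorem~\ref{thm:B}\ref{it:B1} applies. Since $M(g_0,\ldots,g_m)$ is at most the product of the Hardy--Littlewood maximal functions of the $g_j$, H\"older's inequality yields \ref{it:A1}. The implication \ref{it:A1}$\Rightarrow$\ref{it:A2} is immediate.

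Assume \ref{it:A2}. Then the set of tensors $\tL_R(\vec f)$ with $\|f_j\|_{L^{p_j}(\R^d;X_j)}\leq1$ for all $j$ is weakly bounded in the projective tensor product. By the uniform boundedness principle it is bounded in norm, that is, $\mc C(X_0,\ldots,X_m)<\infty$. By Proposition~\ref{prop:transfer}, the constants $\mc C(\ell^{q_0}_n,\ldots,\ell^{q_m}_n)$ are then bounded in $n$. Theorem~\ref{thm:C}\ref{it:C1} now shows that \ref{it:A3} holds.
\end{proof}

\end{document}
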